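\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\unorm}[1]{\|#1\|_{u^{d+1}}}
\newcommand{\Unorm}[1]{\|#1\|_{U^{d+1}}}
\newcommand{\Lift}{\texttt{Lift}}
\newcommand{\FindPoly}{\texttt{Find-Polynomial}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Poly}{Poly}
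\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Goldreich-Levin Theorems in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Goldreich-Levin algorithm finds the linear phases that correlate with a function given by an oracle. Tulsiani and Wolf gave a quadratic analogue, and a cubic one is also known. We give an algorithm for every degree $d$ and every prime field. Given a bounded function on $\F_p^n$, it finds a polynomial phase of degree $d$ whose correlation with the function is within $\eps$ of the maximum, in time $n^{d+1}\exp(O(\log^{2^{d-1}}(1/\eps)))$. For fixed $\eps$ it makes $O(n^d)$ queries, which is optimal. For $d=2$ it makes $n^2\poly(1/\eps)$ queries.

The proof uses no inverse theorem. Consequently any inverse theorem for the Gowers norms over $\F_p^n$ becomes algorithmic, with its own bounds, and so do the associated decomposition theorems. We also obtain a decoder for Reed-Muller codes of every order which works at any distance from the code.

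Finally, we show that under the randomized exponential time hypothesis the dependence on $\eps$ cannot be made polynomial. Over $\F_2$ the best exponent of $\log(1/\eps)$ is exactly $2$ when $d=2$, and is $2^{\Theta(d)}$ in general.
\end{abstract}

\section{Introduction}

A decomposition theorem in higher-order Fourier analysis writes a bounded function on $\F_p^n$ as a short combination of polynomial phases of degree $d$, plus a term that is small in the Gowers $U^{d+1}$ norm. Such theorems are proved by repeatedly subtracting a phase that correlates with what is left of the function. To compute the decomposition one must be able to find this phase, while reading only a tiny part of the function.

For $d=1$ this is done by the algorithm of Goldreich and Levin \cite{GL}. Tulsiani and Wolf \cite{TW} treated $d=2$ by making Samorodnitsky's proof \cite{Sam} of the $U^3$ inverse theorem algorithmic. Given $f:\F_2^n\to\{-1,1\}$ with $\|f\|_{U^3}\ge\eps$, they find a quadratic phase with correlation $\eta=\exp(-\eps^{-O(1)})$ in time $n^4\log n\cdot\poly(1/\eta)$. The correlation was made quasipolynomial in \cite{BRTW}.

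Two recent results represent the state of the art in degree $2$. Bri\"et and Castro-Silva \cite{BC} (see also \cite{CBADG}), adapting a quantum algorithm from \cite{CGYZ}, find a quadratic phase whose correlation is within $\eps$ of the maximum. They use $n^2\log n\cdot(1/\eps)^{O(\log(1/\eps))}$ queries and time $O_\eps(n^3)$. Arunachalam, Dutt, Grewal and Gupte \cite{ADGG} find correlation $\tau^{O(1)}$ in time $\poly(n,1/\tau)$, where $\tau$ is the maximum. They ask whether there is also a proper agnostic learner, that is, whether correlation $\tau-\eps$ can be reached in polynomial time.

Much less is known in higher degree. Kim, Li and Tidor \cite{KLT} obtained a cubic algorithm by following a proof of the $U^4$ inverse theorem, whose losses it inherits. For general $d$, Bhattacharyya, Hatami and Tulsiani \cite{BHT} handle inputs which are themselves polynomial phases of bounded degree. We know of no algorithm for arbitrary inputs that runs in time polynomial in $n$ when $d\geq4$, and of none that approaches the maximum correlation when $d=3$. This paper gives one for all $d$.

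\paragraph{Connections to Reed-Muller codes.}
For a Boolean function, maximizing the correlation with a phase of degree $d$ means finding a nearest codeword in the Reed-Muller code of order $d$. Beyond the list-decoding radius the number of nearby codewords can be exponential in $n$, so they cannot all be listed. Our algorithm finds one codeword whose relative distance from the input exceeds the minimum by at most $\eps$, whatever that minimum is.

\subsection{Overview of results and techniques}

Fix a prime $p$ and a degree $d\ge2$. All implied constants may depend on $p$ and $d$. Write $\unorm f$ for the maximum of $|\ip{f,e(P)}|$ over polynomials $P$ of degree at most $d$. The upper bounds below hold both for classical and for non-classical polynomials; definitions are in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $\eps,\delta\in(0,1/2)$ and $\ell=\log(1/\eps)$. There is a randomized algorithm \FindPoly\ which, given oracle access to a $1$-bounded $f:\F_p^n\to\C$, outputs with probability at least $1-\delta$ a polynomial $P$ of degree at most $d$ such that
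\[ |\ip{f,e(P)}|\ \ge\ \unorm f-\eps. \]
Its running time is $n^{d+1}\exp(O(\ell^{2^{d-1}}))\log^2(1/\delta)$. Its queries are non-adaptive, and their number is at most
\[ \Big(n^d\,\eps^{-O(1)}+n^{d-2}\exp\big(O(\ell^{2^{d-2}})\big)\Big)\log(1/\delta). \]
\end{theorem}

For $d=2$ and constant $\delta$ this is $n^2\eps^{-O(1)}$ queries. Compared with \cite{BC}, the dependence on $\eps$ becomes polynomial and the factor $\log n$ disappears. The order $n^d$ is optimal. Indeed, if $f=(-1)^P$ and $\eps<2^{1-d}$, the output determines $P$ up to a constant, and each query reveals one bit.

One would like the running time to be $\poly(n,1/\eps)$. We show that this is impossible under the randomized exponential time hypothesis (ETH), which answers the question of \cite{ADGG} negatively under that hypothesis. In fact the exponent of $\ell$ has to grow exponentially with $d$.

\begin{theorem}\label{thm:lower}
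Let $p=2$ and $c_d=\max\{d,\ \frac12(3/2)^{\lfloor(d-3)/2\rfloor}\}$. Under the randomized ETH, no algorithm achieves the correlation guarantee of Theorem~\ref{thm:main} for classical polynomials, with $\delta=1/3$, in time $\poly(n)\exp(o(\ell^{c_d}))$.
\end{theorem}

Call $\eta(\cdot)$ an \emph{inverse bound} if $\Unorm f\ge\eps$ implies $\unorm f\ge\eta(\eps)$ for all $n$ and all $1$-bounded $f$. With non-classical polynomials, a positive inverse bound exists for all $p$ and $d$ \cite{TZ}. One can take $\eta(\eps)=(\eps/2)^{O(1)}$ for $d=2$ \cite{GGMT} and for $d=3$ \cite{GP}, and $\eta(\eps)=\exp(-\log^{O(1)}(2/\eps))$ whenever $p>d$ \cite{Mil}. Theorem~\ref{thm:main} makes each of these results algorithmic, at the loss of a factor $2$ in the correlation. It also extends the decomposition theorem \cite[Theorem 1.1]{TW} to every degree.

\begin{theorem}\label{thm:decomp}
Let $\eps,\delta\in(0,1/2)$ and $B\ge1$, and let $\eta=\eta(\eps/B)<1/2$ be the value of an inverse bound. Given $\eta$ and oracle access to a $1$-bounded $f$, one can compute with probability at least $1-\delta$ coefficients $c_i$ and polynomials $P_i$ of degree at most $d$ such that
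\[ f=c_1e(P_1)+\dots+c_ke(P_k)+g+r,\qquad k\le 8/\eta^2,\quad \Unorm g\le\eps,\quad \|r\|_1\le \frac1{2B}. \]
The running time is $n^{2d}\exp(O(\log^{2^{d-1}}(1/\eta)))\log^2(1/\delta)$.
\end{theorem}

If only the value of the maximum is wanted, the number of queries need not depend on $n$. For the distance to a Reed-Muller code this was shown by Hatami and Lovett \cite{HL} using higher-order regularity lemmas. We obtain a quasipolynomial bound, which is polynomial for $d=2$.

\begin{theorem}\label{thm:estimate}
With $\exp(O(\ell^{2^{d-2}}))$ non-adaptive queries to a $1$-bounded $f$, one can estimate $\unorm f$ to within $\eps$ with probability at least $2/3$.
\end{theorem}

The proofs rest on three ideas.

\paragraph{Derivatives as unknowns.}
Suppose that $\ip{f,(-1)^P}=\tau$ and that $V$ is a random subspace of dimension $O(\log(1/\tau))$. For most $x$,
\[ \E_{v\in V}f(x+v)(-1)^{P(x+v)-P(x)}\approx\tau\,(-1)^{P(x)}. \]
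Thus $P$ can be decoded from $f$ and a few derivatives of $P$. This is the argument of Bogdanov and Viola \cite{BV}, and similar averaging over a subspace appears in \cite{GL,GKZ}. We do not try to find the true derivatives, which $f$ need not determine. We instead search for \emph{any} polynomials of degree $d-1$ from which the decoder produces a function that passes a low-degree test and correlates with $f$.

\paragraph{A class of problems closed under lowering the degree.}
The new task is no longer a correlation problem. It asks for several polynomials that maximize the average of a payoff on small affine subspaces. We show that every problem of this kind reduces to another one of smaller degree. In general the decoder recovers the polynomials of top degree only modulo a subgroup, on which the payoff hardly depends, and we fill in the missing part at random. Such a step is to be expected, since a correlating polynomial cannot always be approximated by a function of boundedly many random translates of $f$ \cite{JST}.

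\paragraph{Hardness from ideals with few generators.}
Forcing a polynomial to vanish on $t$ varieties of bounded degree costs only $\log(1/\eps)=O(t)$. We show that membership in an ideal with $t$ generators can be simulated by an ideal with $O(t^{2/3})$ generators, if the degree is raised by $2$. Iterating this gives the exponential term in Theorem~\ref{thm:lower}. The construction is in the spirit of the complicated ideals with few low-degree generators in \cite{McC}. An ETH lower bound of $\exp(\Omega(n^2))$ for a related problem about the stabilizer polytope is given in \cite{LEO}.

\section{Preliminaries}\label{sec:prelim}

We write $G=\F_p^n$, $Q=p^d$, $e(\theta)=\exp(2\pi i\theta)$ and $\ip{f,g}=\E_xf(x)\overline{g(x)}$. Logarithms are to base $2$. The Gowers norm $\Unorm f$ is the $2^{d+1}$-th root of the average of $\partial_{h_1}\cdots\partial_{h_{d+1}}f(x)$, where $\partial_hf(x)=f(x+h)\overline{f(x)}$.

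Let $X$ be a finite vector space over $\F_p$ and $Y$ an abelian group. For $F:X\to Y$ put $D_hF(x)=F(x+h)-F(x)$. We say that $F$ is a \emph{polynomial of degree at most $j$}, and write $F\in\Poly_j(X,Y)$, if $D_{h_1}\cdots D_{h_{j+1}}F=0$ for all $h_1,\dots,h_{j+1}$. Composing with an affine map on the right or a homomorphism on the left does not increase the degree.

The classical polynomials of degree at most $d$ are the elements of $\Poly_d(G,H)$ with $H=p^{-1}\Z/\Z$. The non-classical ones are the elements of $\Poly_d(G,\R/\Z)$. These take values in a coset of $Q^{-1}\Z/\Z$ \cite{TZ}, so for the purpose of correlation we may take $H=Q^{-1}\Z/\Z$. We fix one of these two choices of $H$.

Let $\Aff(s,X)$ be the vector space of affine maps $\F_p^s\to X$, which we identify with $X^{s+1}$ by taking coefficients. If $F\in\Poly_j(X,Y)$, then $A\mapsto F\circ A$ is a polynomial of degree at most $j$ on $\Aff(s,X)$, because each map $A\mapsto A(u)$ is linear. A random $B\in\Aff(s,\F_p^t)$ fails to be injective with probability at most $p^{s-t}$. If $B$ is injective and $A'$ is uniform in $\Aff(t,X)$, then $A'\circ B$ is uniform in $\Aff(s,X)$.

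\begin{lemma}\label{lem:basic}
Let $F\in\Poly_j(X,Y)$.
\begin{enumerate}
\item[(a)] If $F\neq0$, then $F$ is non-zero on at least a $2^{-j}$ fraction of $X$.
\item[(b)] Suppose that $X=X_1\times\dots\times X_n$, and let $\pi_I$ set the coordinates outside $I$ to zero. Then
\[ F=\sum_{|I|\le j}\mu_I\,F\circ\pi_I,\qquad\text{where}\quad \mu_I=\sum_{J\supseteq I,\ |J|\le j}(-1)^{|J\setminus I|}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is clear for constant $F$. Otherwise some $D_hF$ is non-zero, and its support is at most twice as large as that of $F$, so induction applies. For (b), put $F^J=\sum_{I\subseteq J}(-1)^{|J\setminus I|}F\circ\pi_I$. M\"obius inversion gives $F=\sum_JF^J$. The value $F^J(x)$ is a $|J|$-fold derivative of $F$ at $0$, so it vanishes when $|J|>j$.
\end{proof}

The component $F^J$ depends only on the coordinates in $J$, and vanishes when one of them is zero. We store a polynomial as the tables of its $O(n^j)$ components. Running times count operations on words of $O(\log n)$ bits. We round $f$ to $O(\ell)$ bits, after which all our arithmetic can be done exactly in a fixed cyclotomic field.

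We also need the low-degree test of Alon et al.\ \cite{AKKLR}. We include the standard proof, since we use it with values in an arbitrary abelian group. For $x\in X$ and $h\in X^{j+1}$, define the \emph{vote}
\[ v(x,h)=-\sum_{\omega\in\{0,1\}^{j+1}\setminus\{0\}}(-1)^{|\omega|}\sigma(x+\omega\cdot h) \]
of a function $\sigma:X\to Y$. Then $\sigma\in\Poly_j(X,Y)$ exactly when $\sigma(x)=v(x,h)$ for all $x,h$.

\begin{lemma}[Low-degree test]\label{lem:test}
If $\Pr_{x,h}[\sigma(x)\ne v(x,h)]\le\rho\le2^{-2j-5}$, then $\sigma$ differs from some $\tilde\sigma\in\Poly_j(X,Y)$ on at most a $2\rho$ fraction of $X$.
\end{lemma}
\begin{proof}
Fix $x$ and choose $h,h'$ at random. For $\omega\ne0$ the pairs $(x+\omega\cdot h,h')$ and $(x+\omega\cdot h',h)$ are uniform. If the test passes at all of them, then both $v(x,h)$ and $v(x,h')$ equal $\sum_{\omega,\omega'\ne0}(-1)^{|\omega|+|\omega'|}\sigma(x+\omega\cdot h+\omega'\cdot h')$. Hence $v(x,h)$ takes some value $\tilde\sigma(x)$ with probability at least $1-2^{j+2}\rho>1/2$. It follows that $\Pr[\sigma\ne\tilde\sigma]\le2\rho$.

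Now fix $x$ and $h$. Choose independent uniform $y_0,\dots,y_{j+1}\in X^{j+1}$ and put $h^\omega=y_0+\sum_l\omega_ly_l$. With probability at least $1-2^{2j+3}\rho$ we have $\tilde\sigma(x+\omega\cdot h)=v(x+\omega\cdot h,h^\omega)$ for all $\omega$. In that case
\[ \sum_\omega(-1)^{|\omega|}\tilde\sigma(x+\omega\cdot h)=-\sum_{\omega'\ne0}(-1)^{|\omega'|}\sum_\omega(-1)^{|\omega|}\sigma\Big(x+\omega'\cdot y_0+\sum_l\omega_l(h_l+\omega'\cdot y_l)\Big). \]
Each inner sum is taken over a uniformly random cube, so it vanishes with probability at least $1-\rho$. Since $(2^{2j+3}+2^{j+1})\rho<1$, the left-hand side is zero.
\end{proof}

\section{From correlations to decompositions}

We first deduce Theorem~\ref{thm:decomp} from Theorem~\ref{thm:main}. The argument is the truncation argument of \cite[Section 3]{TW}, written for complex-valued functions.

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
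Let $\psi(z)=|z|^2/2$ for $|z|\le B$, and $\psi(z)=B|z|-B^2/2$ otherwise. The gradient of $\psi$ is the nearest-point projection $\tau$ onto the disc of radius $B$. Since $\tau$ is $1$-Lipschitz,
\begin{equation}\label{eq:smooth}
\psi(z-y)\le\psi(z)-\re(\tau(z)\bar y)+|y|^2/2.
\end{equation}
Start with $h=f$ and repeat the following step. Put $g=\tau(h)$, run \FindPoly\ on $g/B$ with accuracy $\eta/4$ to obtain $P$, and compute by sampling an estimate $c$ of $\ip{g,e(P)}$ with error at most $B\eta/8$. If $|c|<B\eta/2$, stop. Otherwise replace $h$ by $h-c\,e(P)$. Allow each step to fail with probability $\delta\eta^2/10$.

By \eqref{eq:smooth}, each replacement lowers $\E\psi(h)$ by at least $|c|^2/2-|c|B\eta/8\ge\eta^2/16$. Initially $\E\psi(h)\le1/2$, so there are at most $8/\eta^2$ replacements. When we stop, $\unorm{g/B}<\eta$, and therefore $\Unorm g<\eps$. The remainder $r=h-g$ satisfies $|r|\le\psi(h)/B$, which gives $\|r\|_1\le1/(2B)$. A query to $g$ takes time $O(n^d/\eta^2)$, and the bound on the running time follows.
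\end{proof}

\section{Finding correlated polynomial phases over $\F_p^n$}\label{sec:alg}

We prove Theorem~\ref{thm:main} by induction on the degree, within the following class of problems.

\begin{definition}
A \emph{local problem} of degree $j$ and arity $s$ consists of finite abelian groups $H_0,\dots,H_j$ of exponent dividing $Q$, and a payoff $\Phi(A,b)\in[-1,1]$ defined for $A\in\Aff(s,G)$ and for all functions $b:\F_p^s\to H_0\times\dots\times H_j$. A \emph{solution} is a tuple $R=(R_0,\dots,R_j)$ with $R_i\in\Poly_i(G,H_i)$. Its \emph{value} is
\[ \Phi[R]=\E_{A\in\Aff(s,G)}\Phi(A,R\circ A), \]
and $\opt(\Phi)$ is the largest value of a solution.
\end{definition}

Maximizing $\re\ip{f,e(P)}$ is a local problem of degree $d$ and arity $0$. A local problem of degree $0$ has only $|H_0|$ solutions. The next proposition passes from one degree to the one below.

\begin{proposition}[Lowering the degree]\label{prop:lower}
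Let $\Phi$ be a local problem of degree $1\le j\le d$ and arity $s=O(1)$. Let $\gamma\in(0,1/2)$, assume that $n\ge s+\log(4/\gamma)$, and put $k=1+\log|H_j|$. There are a constant $\kappa=\kappa(p,j,s)\in(0,1)$, an integer $m=O(k+\log(1/\gamma))$ and a set of $\exp(O(k^2))$ advice strings, all independent of the payoff, with the following property.

To each linear map $L:\F_p^m\to G$ and each advice string corresponds a local problem $\Phi'$ of degree $j-1$ and arity $O(1)$. Its groups depend only on $m$ and $H_0,\dots,H_j$, and satisfy
\begin{equation}\label{eq:groups}
\log|H'_l|\le\sum_{i=l}^jm^{i-l}\log|H_i|\qquad(0\le l\le j-1).
\end{equation}
With $Z=\exp(O(m))\poly(1+\sum_l\log|H'_l|)$, the following hold.
\begin{enumerate}
\item[(i)] $\Phi'(A',b')$ can be computed in time $nZ$ from $\exp(O(m))$ values of $\Phi$. Their first arguments lie in a set of size $\exp(O(m))$ determined by $A'$ and $L$.
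\item[(ii)] There is an advice string for which $\opt(\Phi')\ge\kappa(\opt(\Phi)-\gamma)$ with probability at least $1/2$ over a uniform choice of $L$.
\item[(iii)] There is a randomized procedure \Lift\ which, given any $L$, any advice string and any solution $R'$ of $\Phi'$, outputs a solution $R$ of $\Phi$ that satisfies $\Phi[R]\ge\Phi'[R']/\kappa-\gamma$ with probability $\Omega(\gamma)$. It uses time $n^{j+1}Z$ and $n^j\exp(O(m))$ values of $\Phi$. Their first arguments lie in a set of size $n^j\exp(O(m))$ determined by $L$ and a part of the random string, which we call the query coins.
\end{enumerate}
\end{proposition}

The proof occupies the next four subsections. We write a solution of $\Phi$ as $(S,P)$, where $S=(R_0,\dots,R_{j-1})$ and $P=R_j$. Let $\Gamma$ be the group of all functions $\F_p^s\to H_j$, so that $\log|\Gamma|=O(k)$. We split the second argument of the payoff in the same way, and take a Fourier expansion in the top component only:
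\[ \Phi(A,a,b)=\sum_{\chi\in\widehat\Gamma}\widehat\Phi(A,a;\chi)\chi(b),\qquad|\widehat\Phi|\le1. \]

An \emph{advice string} is a list $(\chi_1,\zeta_1),\dots,(\chi_r,\zeta_r)$ with $0\le r\le\log|\Gamma|$, in which $\chi_i\in\widehat\Gamma$ and $\zeta_i$ is a $4Q$-th root of unity. It defines a homomorphism $\lambda:\Gamma\to Y=(\Z/Q\Z)^r$ by $\chi_i(b)=e(\lambda_i(b)/Q)$. For a vector space $U$ and $q\in\Poly_j(U,H_j)$, define
\[ \lambda_q:\Aff(s,U)\to Y,\quad\lambda_q(A)=\lambda(q\circ A),\qquad\text{and}\qquad K(U)=\{q\in\Poly_j(U,H_j):\lambda_q=0\}. \]
The map $\lambda_q$ has degree at most $j$. For an affine map $\phi:U'\to U$, composition with $\phi$ is a homomorphism $K(U)\to K(U')$. If $\phi$ is injective then it has an affine left inverse, so this homomorphism is onto and preserves the uniform distribution. Finally, put $K=K(\F_p^s)\le\Gamma$ and
\begin{equation}\label{eq:smoothed}
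\Phi^K(A,a,b)=\E_{q\in K}\Phi(A,a,b+q)=\sum_{\chi\in K^\perp}\widehat\Phi(A,a;\chi)\chi(b).
\end{equation}

\subsection{Decoding a polynomial from its derivatives}

Let $w_1,\dots,w_m$ be the images under $L$ of the standard basis. For $\alpha\in\{0,\dots,p-1\}^m$ put $|\alpha|=\sum\alpha_i$ and $D^\alpha=D_{w_1}^{\alpha_1}\cdots D_{w_m}^{\alpha_m}$. Translation by $w$ is the operator $1+D_w$. Hence, for $y\in\F_p^m$ identified with $\{0,\dots,p-1\}^m$,
\begin{equation}\label{eq:newton}
R_i(x+Ly)=\sum_{|\alpha|\le i}\binom y\alpha D^\alpha R_i(x),\qquad\text{where}\quad\binom y\alpha=\prod_l\binom{y_l}{\alpha_l}.
\end{equation}

The new problem has one unknown $R'_{i,\alpha}\in\Poly_{i-|\alpha|}(G,H_i)$ for each pair $(i,\alpha)\ne(j,0)$ with $|\alpha|\le i\le j$. All these unknowns have degree at most $j-1$. Collecting them by degree defines the groups $H'_l$ and gives \eqref{eq:groups}. The \emph{honest} solution attached to $R$ is $R'_{i,\alpha}=D^\alpha R_i$.

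Let $R'$ be any solution, honest or not, and put $S=(R'_{i,0})_{i<j}$. For $A\in\Aff(s,G)$ and $C\in\Aff(s,\F_p^m)$ define functions of $u\in\F_p^s$ by
\[ a_{A,C}(u)=\Big(\sum_{|\alpha|\le i}\binom{C(u)}\alpha R'_{i,\alpha}(A(u))\Big)_{i<j},\qquad
\Delta_{A,C}(u)=\sum_{0<|\alpha|\le j}\binom{C(u)}\alpha R'_{j,\alpha}(A(u)). \]
By \eqref{eq:newton}, the honest solution has $a_{A,C}=S\circ(A+LC)$ and $\Delta_{A,C}=P\circ(A+LC)-P\circ A$.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\texttt{Decode}$(A)$
\begin{itemize}
\item[-] For each $i\le r$, compute $z_i=\E_{C}\,\widehat\Phi(A+LC,a_{A,C};\chi_i)\,\chi_i(\Delta_{A,C})$.
\item[-] Let $\sigma_i(A)\in\Z/Q\Z$ be the $y$ that maximizes $\re(e(y/Q)z_i\bar\zeta_i)$, with ties broken by a fixed rule.
\item[-] Output $\sigma(A)=(\sigma_1(A),\dots,\sigma_r(A))\in Y$.
\end{itemize}
\end{minipage}}
\medskip

The value $\sigma(A)$ depends on $R'$ only through $R'\circ A$. It is computed from $\exp(O(m+k))$ values of $\Phi$, whose first arguments have the form $A+LC$.

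\begin{lemma}\label{lem:decode}
For every solution $(S,P)$ of $\Phi$ there is an advice string, independent of $L$, such that $|\Phi^K[S,P]-\Phi[S,P]|\le\gamma/2$ and, for the honest $R'$,
\[ \Pr_{L,A}[\sigma(A)\ne\lambda_P(A)]\le4rQ^2|\Gamma|^2\gamma^{-2}p^{s+1-m}. \]
\end{lemma}
\begin{proof}
Put $g_\chi(A)=\widehat\Phi(A,S\circ A;\chi)\chi(P\circ A)$ and $c_\chi=\E_Ag_\chi(A)$, so that $\Phi[S,P]=\sum_\chi c_\chi$. Let $\theta=\gamma/(2|\Gamma|)$ and $\Lambda=\{\chi:|c_\chi|\ge\theta\}$. Choose $r\le\log|\Gamma|$ elements $\chi_i\in\Lambda$ that generate the same group as $\Lambda$. Choose $\zeta_i$ at angle at most $\pi/(4Q)$ from $c_{\chi_i}$.

Taking $A$ to be the identity in the definition of $K$ shows that $K\subseteq\ker\lambda$. Hence $\Lambda\subseteq K^\perp$. By \eqref{eq:smoothed}, the values $\Phi^K[S,P]$ and $\Phi[S,P]$ differ by at most $|\Gamma|\theta=\gamma/2$.

Fix $i$ and write $\chi=\chi_i$. For the honest solution,
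\[ \chi(P\circ A)z_i=\E_Cg_\chi(A+LC). \]
If the $s+1$ coefficient vectors of $C-C'$ are linearly independent, then $A+LC$ and $A+LC'$ are independent and uniform as $A$ and $L$ vary. This holds for all but a $p^{s+1-m}$ fraction of pairs $(C,C')$. The right-hand side therefore has mean $c_\chi$ and variance at most $p^{s+1-m}$. By Chebyshev's inequality it lies within $\theta/Q$ of $c_\chi$, except with probability $Q^2\theta^{-2}p^{s+1-m}$.

When it does, the argument of $\chi(P\circ A)z_i\bar\zeta_i$ is at most $\arcsin(1/Q)+\pi/(4Q)<\pi/Q$ in absolute value. This forces $\sigma_i(A)=\lambda_i(P\circ A)$. A union bound over $i$ finishes the proof.
\end{proof}

\subsection{Testing the decoded function}

For a dishonest $R'$ the function $\sigma$ may be meaningless, so we need a local test that it has the form $\lambda_P$. Let $t=(j+2)(s+1)$, let $\cB$ be the set of injective maps in $\Aff(s,\F_p^t)$, and put
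\[ T=|\cB|,\qquad\rho_0=2^{-2j-6}/T,\qquad\kappa=\rho_0/2. \]
More than a $1-2^{-j}$ fraction of $\Aff(s,\F_p^t)$ lies in $\cB$. By Lemma~\ref{lem:basic}(a),
\begin{equation}\label{eq:inj}
\text{a polynomial of degree at most $j$ on $\Aff(s,\F_p^t)$ that vanishes on $\cB$ is zero.}
\end{equation}
For $A'\in\Aff(t,G)$ let
\[ \cC(A')=\{q\in\Poly_j(\F_p^t,H_j):\ \lambda_q(B)=\sigma(A'\circ B)\text{ for all }B\in\cB\}. \]
Call $A'$ \emph{consistent} if this set is non-empty.

\begin{lemma}[Gluing]\label{lem:glue}
Suppose that the fraction of inconsistent $A'$ is $\rho\le\rho_0$. Then there is $P\in\Poly_j(G,H_j)$ such that $\Pr_A[\sigma(A)\ne\lambda_P(A)]\le2\rho$.
\end{lemma}
\begin{proof}
Divide the $t$ coordinates into groups of size $s+1$, numbered $0,\dots,j+1$. Let $B_i$ send $u$ to the vector $(1,u)$ placed in group $i$. For $\omega\in\{0,1\}^{j+1}$, the map $B_\omega=B_0+\sum_{i\ge1}\omega_iB_i$ is injective. For uniform $A'$, the maps $A'\circ B_\omega$ form a uniformly random $(j+1)$-dimensional cube in $\Aff(s,G)$. If $q\in\cC(A')$, the alternating sum of $\sigma$ over this cube is $\sum_\omega(-1)^{|\omega|}\lambda_q(B_\omega)=0$. By Lemma~\ref{lem:test}, $\sigma$ differs from a polynomial $\tilde\sigma$ of degree at most $j$ on at most a $2\rho$ fraction of inputs.

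Next we show that $\tilde\sigma$ is consistent everywhere. Let $W\le Y^{\cB}$ be the subgroup of all tuples $(\lambda_q(B))_{B\in\cB}$. The map
\[ A'\mapsto(\tilde\sigma(A'\circ B))_{B\in\cB}+W\in Y^{\cB}/W \]
is a polynomial of degree at most $j$. It is non-zero with probability at most $\rho+2T\rho<2^{-j}$, so it is identically zero. Thus for every $A'$ there is a $q$ with $\tilde\sigma(A'\circ B)=\lambda_q(B)$ for all $B\in\cB$. Both sides have degree at most $j$ in $B$. By \eqref{eq:inj}, they agree for all $B\in\Aff(s,\F_p^t)$.

For $|I|\le j$ let $G_I=\pi_I(G)$. Since $t\ge j$, there are linear maps $A':\F_p^t\to G_I$ and $\phi:G_I\to\F_p^t$ whose composite $A'\circ\phi$ is the identity. Take $q$ as above for this $A'$ and put $q_I=q\circ\phi$. Then $\tilde\sigma=\lambda_{q_I}$ on $\Aff(s,G_I)$. Now apply Lemma~\ref{lem:basic}(b) to $\tilde\sigma$ on $\Aff(s,G)=(\F_p^{s+1})^n$. This gives
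\[ \tilde\sigma(A)=\sum_{|I|\le j}\mu_I\tilde\sigma(\pi_I\circ A)=\sum_{|I|\le j}\mu_I\lambda(q_I\circ\pi_I\circ A)=\lambda_P(A) \]
for $P=\sum_{|I|\le j}\mu_I\,q_I\circ\pi_I$.
\end{proof}

\subsection{Obtaining a problem of lower degree}

Fix $\iota\in\cB$. The new problem has arity $t$ and payoff
\[ \Phi'(A',R'\circ A')=\begin{cases}\displaystyle\kappa\E_{q\in\cC(A')}\Phi(A'\circ\iota,\ S\circ A'\circ\iota,\ q\circ\iota)&\text{if $A'$ is consistent,}\\ -1&\text{otherwise.}\end{cases} \]
The right-hand side uses $R'$ only through the table $R'\circ A'$, and the same formulas make sense for an arbitrary table $b'$. There are $\exp(O(k))$ candidates for $q$, and we shall take $m\ge k$. Part (i) of Proposition~\ref{prop:lower} follows.

\begin{claim}\label{clm:payoff}
Let $P\in\Poly_j(G,H_j)$, and suppose that $\sigma(A'\circ B)=\lambda_P(A'\circ B)$ for all $B\in\cB$. Then $A'$ is consistent, and with $A=A'\circ\iota$ we have $\Phi'(A',R'\circ A')=\kappa\,\Phi^K(A,S\circ A,P\circ A)$.
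\end{claim}
\begin{proof}
By \eqref{eq:inj}, $\cC(A')=P\circ A'+K(\F_p^t)$. Composition with $\iota$ takes the uniform distribution on this coset to the uniform distribution on $P\circ A+K$.
\end{proof}

If $\sigma$ and $\lambda_P$ differ on a $\beta$ fraction of inputs, then the hypothesis of the claim fails for at most a $T\beta$ fraction of $A'$.

To prove part (ii), apply Lemma~\ref{lem:decode} to an optimal $(S,P)$. Choose $m=O(k+\log(1/\gamma))$ so that the probability in that lemma is at most $\kappa\gamma/(8T)$ for every $r\le\log|\Gamma|$. For at least half of all $L$, the honest $R'$ then has $\beta\le\kappa\gamma/(4T)$. For these $L$,
\[ \Phi'[R']\ge\kappa\Phi^K[S,P]-2T\beta\ge\kappa(\opt(\Phi)-\gamma). \]

In the other direction, the penalty for inconsistency pays for all decoding errors.

\begin{lemma}\label{lem:sound}
For any $L$, any advice string and any $R'$, either $\Phi'[R']<-\kappa$, or there is $P\in\Poly_j(G,H_j)$ such that $\Pr[\sigma\ne\lambda_P]\le2\rho_0$ and $\Phi'[R']\le\kappa\Phi^K[S,P]$.
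\end{lemma}
\begin{proof}
Let $\rho$ be the fraction of inconsistent $A'$. If $\rho>\rho_0$, then $\Phi'[R']\le\kappa-\rho<-\kappa$. Otherwise take $P$ from Lemma~\ref{lem:glue}. Consider the difference between $\Phi'(A',R'\circ A')$ and the expression in Claim~\ref{clm:payoff}. It vanishes outside a set of density at most $2T\rho$, which contains every inconsistent $A'$. On that set it is at most $2\kappa$, and at inconsistent $A'$ it is at most $2\kappa-1$. Its mean is therefore at most $4\kappa T\rho-\rho\le0$.
\end{proof}

\subsection{Lifting a solution}

It remains to recover $P$ modulo $K(G)$ and to choose a random representative. Correcting each of the $O(n^j)$ values we need by a majority vote would cost a factor $\log n$. We avoid this by decoding in blocks. Let $w=\lceil c(\log n)^{1/j}\rceil$ for a small constant $c>0$, and let $N$ be a large constant multiple of $\log n$. Divide $[n]$ into $\lceil n/w\rceil$ blocks of size at most $w$.

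\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\Lift$(R')$
\begin{itemize}
\item[-] Draw independent uniform $A_i\in\Aff(s,G)$ and $h_i\in\Aff(s,G)^{j+1}$ for $i\le N$. These are the query coins.
\item[-] For each union $J$ of at most $j$ blocks, compute the votes $v(\pi_J\circ A_i,h_i)$ of $\sigma$. For each of the $r$ coordinates of $Y$, find a polynomial $\Aff(s,G_J)\to\Z/Q\Z$ of degree at most $j$ that agrees with the most votes. Call the resulting $Y$-valued map $\sigma_J$.
\item[-] For each $I$ with $|I|\le j$, fix such a $J$ containing $I$. Independently choose $q_I$ uniformly among the $q\in\Poly_j(G_I,H_j)$ with $\lambda_q=\sigma_J$ on $\Aff(s,G_I)$. If there are none, put $q_I=0$.
\item[-] Output $(S,P')$, where $P'=\sum_{|I|\le j}\mu_I\,q_I\circ\pi_I$.
\end{itemize}
\end{minipage}}
\medskip

\begin{proof}[Proof of Proposition~\ref{prop:lower}(iii)]
The output is always a solution of $\Phi$. If $\Phi'[R']<-\kappa$ there is nothing more to prove about its value, so let $P$ be given by Lemma~\ref{lem:sound}.

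Fix $J$. The vote $v(\pi_J\circ A_i,h_i)$ reads $\sigma$ at fewer than $2^{j+1}$ points, each uniformly distributed. It therefore differs from $\lambda_P(\pi_J\circ A_i)$ with probability at most $2^{j+2}\rho_0\le2^{-j-4}$, independently for different $i$. By Lemma~\ref{lem:basic}(b) there are $Q^{O(w^j)}$ polynomials $\Aff(s,G_J)\to\Z/Q\Z$ of degree at most $j$, which is $O(\sqrt n)$ when $c$ is small. By Lemma~\ref{lem:basic}(a), the Chernoff bound and a union bound, the following hold for all $J$ with probability at least $1/2$:
\begin{itemize}
\item at most $2^{-j-2}N$ votes are wrong;
\item each non-zero polynomial of this kind is non-zero at more than $2^{-j-1}N$ of the points $\pi_J\circ A_i$.
\end{itemize}
Fix query coins for which they hold. Then $\sigma_J=\lambda_P$ on $\Aff(s,G_J)$ for every $J$.

It follows that $q_I=P|_{G_I}+k_I$, where the $k_I$ are independent and uniform in $K(G_I)$. The map $(k_I)_I\mapsto\sum_I\mu_Ik_I\circ\pi_I$ is a homomorphism into $K(G)$. It is onto, because by Lemma~\ref{lem:basic}(b) it sends the restrictions of any element of $K(G)$ back to that element. Hence $P'$ is uniform on $P+K(G)$. For each injective $A$, the function $P'\circ A$ is then uniform on $P\circ A+K$. Therefore
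\[ \E_{P'}\Phi[S,P']\ge\Phi^K[S,P]-2p^{s-n}\ge\Phi'[R']/\kappa-\gamma/2. \]
Since values lie in $[-1,1]$, we have $\Phi[S,P']\ge\Phi'[R']/\kappa-\gamma$ with probability $\Omega(\gamma)$.

For the cost, note that there are $O((n/w)^jN)=O(n^j)$ votes, at positions determined by the query coins. Each needs $O(1)$ calls to \texttt{Decode}. These calls evaluate $R'$ at points $x+y$, where $x$ has at most $jw$ non-zero coordinates and $y$ is one of $O(\log n)$ fixed offsets. The components of each translate $R'(\cdot+y)$ can be computed in advance in time $n^{j-1}Z$. After that, an evaluation involves only $O(w^{j-1})$ components. The search for $\sigma_J$ takes time $nZ$ for each $J$, and the search for $q_I$ takes time $Z$ for each $I$. The total is $n^{j+1}Z$.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n=O(\ell)$, we read all of $f$ and try all $\exp(O(\ell^d))$ polynomials. This is within the stated bounds, since $d\le2^{d-1}$. So assume that $n$ exceeds a large constant multiple of $\ell$.

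Fix a set of $O(1/\eps)$ points $u$ of the unit disc such that every point of the unit circle is within $\eps/5$ of one of them. For each $u$ let $\Phi_d$ be the problem of arity $0$ with $H_d=H$, all other groups trivial, and payoff $\Phi_d(x,b)=\re(uf(x)e(-b))$. We always have $\Phi_d[P]\le|\ip{f,e(P)}|$, and for some $u$ we have $\opt(\Phi_d)\ge\unorm f-\eps/5$.

Apply Proposition~\ref{prop:lower} for $j=d,\dots,1$ to obtain $\Phi_{j-1}=\Phi_j'$. Denote the parameters at level $j$ by $\kappa_j,m_j,L_j$. Put $\nu_j=\prod_{i>j}\kappa_i=\Omega(1)$, and use the accuracy $\gamma_j=\nu_j\eps/(10d)$. Each use of (ii) or (iii) then loses at most $\eps/(10d)$ in the normalized value $\Phi_j[\cdot]/\nu_j$.

We first bound the groups. Put $\ell_j=\ell^{2^{d-1-j}}$ for $0\le j\le d-1$. We claim that the groups $H_l^{(j)}$ of $\Phi_j$ satisfy
\begin{equation}\label{eq:sizes}
\log|H^{(j)}_l|=O(\ell_j^{\,j-l+1})\qquad(0\le l\le j\le d-1).
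\end{equation}
For $j=d-1$ this follows from \eqref{eq:groups}, since $|H|=O(1)$ and $m_d=O(\ell)$. If it holds for some $j\geq1$, then $m_j=O(\ell_j)$. For $l\le j-1$, \eqref{eq:groups} now gives
\[ \log|H_l^{(j-1)}|=O(\ell_j^{\,j-l+1})=O(\ell_j^{\,2(j-l)})=O(\ell_{j-1}^{\,j-l}), \]
which proves \eqref{eq:sizes}. In particular, $\Phi_0$ has $\exp(O(\ell_0))$ solutions, and there are $\exp(O(\ell_0))$ advice strings at each level.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\FindPoly$(f,\eps,\delta)$
\begin{itemize}
\item[-] Repeat the following round $O(\eps^{-d}\log(1/\delta))$ times. Choose $L_d,\dots,L_1$ and the query coins for all levels at random. For every $u$, every sequence of $d$ advice strings and every solution of $\Phi_0$, apply \Lift\ $d$ times and add the resulting polynomial to a list.
\item[-] Using one set of $O(\eps^{-2}(\ell_0+\log(1/\delta)))$ random points, estimate $|\ip{f,e(P)}|$ to within $\eps/5$ for all $P$ in the list. Output the $P$ with the largest estimate.
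\end{itemize}
\end{minipage}}
\medskip

Within a round, consider the branch that takes the best $u$, the advice given by (ii) at each level, and an optimal solution of $\Phi_0$. The advice at level $j$ is chosen in terms of $\Phi_j$, which does not depend on $L_j$. So the conclusion of (ii) holds at all levels with probability at least $2^{-d}$. The input to \Lift\ at level $j$ is independent of the coins used at that level. So all the lifts succeed with probability $\Omega(\eps^d)$. In that case the list contains a polynomial with correlation at least $\unorm f-2\eps/5$. With probability at least $1-\delta$, some round succeeds and all the estimates are accurate. The output then has correlation at least $\unorm f-4\eps/5$.

By (i) and (iii), the points at which $f$ is read in a round are determined by the maps $L_j$ and the query coins. They are therefore non-adaptive and shared by all branches. Level $j$ accounts for $n^j\exp(O(m_j+\dots+m_d))$ of them. This is at most $n^d\eps^{-O(1)}$ for $j\in\{d-1,d\}$, and at most $n^{d-2}\exp(O(\ell_1))$ for $1\le j\le d-2$. The query bound follows.

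Finally, one value of any $\Phi_j$ takes time $n\exp(O(\ell_0))$. So each of the $\exp(O(\ell_0))$ branches of a round takes time $n^{d+1}\exp(O(\ell_0))$. The last step evaluates each polynomial in the list at each sample point, in time $O(n^d)$ per evaluation. Since $\ell_0=\ell^{2^{d-1}}$, the time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
As before, we may assume that $n$ is large. Make $O(1)$ independent choices of $(L_d,\dots,L_1)$. For each of them, estimate the value of every solution of every resulting $\Phi_0$ to within $\nu_0\eps/5$, using one set of $O(\ell_0/\eps^2)$ random first arguments. By (i), this takes $\exp(O(\ell_1))$ queries. Output the largest estimate divided by $\nu_0$.

By (iii), we always have $\opt(\Phi_0)/\nu_0\le\unorm f+\eps/10$. By (ii), each choice of the maps has probability at least $2^{-d}$ of producing some $\Phi_0$ with $\opt(\Phi_0)/\nu_0\ge\unorm f-3\eps/10$.
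\end{proof}

\section{Lower bounds on the running time}

In this section $p=2$, and polynomials take values in $\F_2$. By the sparsification lemma \cite{IPZ}, the randomized ETH implies that no bounded-error algorithm decides 3-SAT formulas with $N$ clauses in time $2^{o(N)}$. We give one reduction for each term in the definition of $c_d$. Our functions $f$ are real-valued. Since $P$ may be replaced by $P+1$, the maximum of $\ip{f,(-1)^P}$ equals $\unorm f$.

\subsection{Storing an assignment in the coefficients}

\begin{lemma}\label{lem:hard1}
The task of Theorem~\ref{thm:main}, with $n=O(N^{1/d})$ and $\ell=O(N^{1/d})$, suffices to decide a 3-SAT formula with $N$ clauses. The reduction takes time $2^{O(n)}\poly(N)$.
\end{lemma}
\begin{proof}
By introducing copies of variables we may assume that each variable occurs in at most three clauses, at the cost of a constant factor in $N$. Greedily colour the variables with $7$ colours so that variables sharing a clause have different colours. Split $[n]$ into $7$ blocks, one for each colour. With $n=O(N^{1/d})$, we can give the variables $v$ distinct $d$-element subsets $I_v$ of their respective blocks.

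Call the indicator vector $1_I$ an \emph{anchor} if $|I|\le d$ and $I$ is not one of the $I_v$. A polynomial of degree at most $d$ vanishes at all anchors exactly when it has the form $P_\xi=\sum_v\xi_v\prod_{i\in I_v}x_i$. For a non-empty set $S$ of variables from one clause, let $x_S$ be the indicator vector of $\bigcup_{v\in S}I_v$. These points are distinct and are not anchors. Because of the colouring, $P_\xi(x_S)=\sum_{v\in S}\xi_v$.

Fourier expansion of the clauses writes the number of clauses satisfied by $\xi$ as
\[ \mathrm{sat}(\xi)=c_\emptyset+\sum_Sc_S(-1)^{P_\xi(x_S)},\qquad\sum_S|c_S|\le N. \]
Let $f$ be $1$ at each of the $a$ anchors, $c_S/(2N)$ at $x_S$, and $0$ elsewhere. Then
\[ 2^n\ip{f,(-1)^{P_\xi}}=a+(\mathrm{sat}(\xi)-c_\emptyset)/(2N)\ge a-1/2, \]
while every other polynomial gives at most $a-3/2$. For $\eps=2^{-n}/(4N)$, the output of the algorithm is therefore $P_\xi$ or $P_\xi+1$ for an assignment $\xi$ that maximizes $\mathrm{sat}$.
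\end{proof}

\subsection{Ideals with few generators}

Let $\cE$ be the graded ring of polynomials over $\F_2$, in whichever variables are in use, modulo the squares of the variables. Every homogeneous element of positive degree squares to zero. If a function $B$ on $\F_2^n$ has degree at most $j$, write $[B]_j\in\cE$ for the degree-$j$ part of its multilinear expansion. Then $[BC]_{j+i}=[B]_j[C]_i$ whenever $\deg C\le i$. We also regard a homogeneous element of $\cE$ as the function with the same multilinear expansion.

\begin{lemma}[Compression]\label{lem:compress}
Let $I\subseteq\cE$ be generated by at most $t$ homogeneous elements, of degrees between $2$ and $D=O(1)$. Let $q=\lceil t^{1/3}\rceil$, and adjoin new variables $z_1,\dots,z_q,w_1,\dots,w_q$ to obtain $\cE'$. One can construct in polynomial time an ideal $I'\subseteq\cE'$ with $O(t^{2/3})$ homogeneous generators, of degrees between $2$ and $D+1$, such that:
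\begin{enumerate}
\item[(a)] if $W\in I$, then $z_1w_1W\in I'$;
\item[(b)] if $W\in\cE'$ and $z_1w_1W\in I'$, then $W|_{z=w=0}\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Arrange the generators in at most $t/q+D$ batches $(g_{1b},\dots,g_{qb})$, each of a single degree, padding with zeros where needed. Let $I'$ be generated by
\[ G_b=\sum_aw_ag_{ab},\qquad z_aw_{a'}\ \ (a\ne a'),\qquad z_aw_a+z_1w_1\ \ (a\neq1). \]
Modulo the last two families, $z_aG_b$ equals $z_1w_1g_{ab}$. This proves (a).

For (b), regard $F\in\cE'$ as a polynomial in $z,w$ with coefficients in $\cE$. Let $\tr(F)$ be the sum over $a$ of the coefficients of $z_aw_a$. This map vanishes on all multiples of the generators in the last two families. Also $\tr(FG_b)=\sum_aF_ag_{ab}\in I$, where $F_a$ is the coefficient of $z_a$ in $F$. Hence $\tr(I')\subseteq I$. It remains to note that $\tr(z_1w_1W)=W|_{z=w=0}$.
\end{proof}

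We shall enforce divisibility by a generator through vanishing on its zero set. For this the generator must be sufficiently non-degenerate.

\begin{lemma}\label{lem:regular}
Let $g=g_0+m_1+\dots+m_{j+1}$ be homogeneous of degree $D\ge1$, where the $m_i$ are monomials and the $j+2$ summands use disjoint sets of variables. (We allow $g_0=0$.) If a function $B$ of degree at most $j$ vanishes wherever $g$ does, then $[B]_j\in g\cE$.
\end{lemma}
\begin{proof}
As functions, $gB=B$. Comparing parts of degree $j+D$ gives $g[B]_j=0$ in $\cE$. Multiplication by $g$ is a differential on $\cE$, since $g^2=0$. Because the variables are disjoint, this complex is the tensor product of the $j+2$ complexes given by multiplication by $g_0,m_1,\dots,m_{j+1}$. By the K\"unneth formula over $\F_2$, its homology is the graded tensor product of their homologies. Since $m_i\cdot1\ne0$, the homology for $m_i$ vanishes in degree $0$. The homology for $g$ therefore vanishes in degrees at most $j$, so the cycle $[B]_j$ is a boundary.
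\end{proof}

\begin{lemma}\label{lem:hard2}
Let $d\ge3$ and $k=\lfloor(d-3)/2\rfloor$. The task of Theorem~\ref{thm:main}, with $n=\poly(N)$ and $\ell=O(N^{2(2/3)^k})$, suffices to decide a 3-SAT formula with $N$ clauses. The reduction takes time $\poly(N,1/\eps)$, and answers each query in time $\poly(N)$.
\end{lemma}
\begin{proof}
\emph{A rank problem.} Express the formula as a system of quadratic equations over $\F_2$ in unknowns $\xi_1,\dots,\xi_M$, where $M=O(N)$, and put $\xi_0=1$. Replace each product $\xi_a\xi_b$ by an unknown $\tau_{ab}$, and require $\tau$ to be symmetric with $\tau_{00}=1$. The solutions form an affine space of non-zero matrices, which we may assume is non-empty. A symmetric matrix of rank one over $\F_2$ has the form $\xi\xi^T$. So this space contains a matrix of rank one exactly when the formula is satisfiable.

Identify $\tau$ with the form $\sum\tau_{ab}u_av_b$, and write the space as $F+\cL$ with $\cL$ linear. Let $I_0$ be the ideal generated by a basis of $\cL$. It has $O(N^2)$ generators, and its part of degree $2$ is $\cL$.

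\emph{Reducing the number of generators.} Put $j=d-1$. Apply Lemma~\ref{lem:compress} $k$ times, and let $\omega$ be the product of the $k$ monomials $z_1w_1$ that arise. If $d$ is even, multiply $\omega$ by one more new variable. Then $\deg\omega=j-2$.

For each degree $D\in[2,k+2]$, let $\Theta_D$ be a sum of $j+1$ monomials of degree $D$ in disjoint sets of new variables. Replace each generator $g$ by $g+\Theta_{\deg g}$, and add the $\Theta_D$ as generators. We obtain an ideal $I=(g_1,\dots,g_t)$ with $t=O(N^{2(2/3)^k})$, and we may assume $t\ge2$ by repeating a generator. Each $g_i$ has degree at most $k+2\le j$ and satisfies the hypothesis of Lemma~\ref{lem:regular}. Moreover,
\begin{equation}\label{eq:ideal}
W\in\cL\ \Longrightarrow\ \omega W\in I,\qquad\qquad\omega W\in I\ \Longrightarrow\ W|_{u,v}\in I_0,
\end{equation}
where $W|_{u,v}$ is obtained by setting all variables other than $u$ and $v$ to zero. The first implication follows from Lemma~\ref{lem:compress}(a). For the second, set the variables of the $\Theta_D$ to zero, take the coefficient of the extra variable if $d$ is even, and apply Lemma~\ref{lem:compress}(b) $k$ times.

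\emph{The function.} Let $x$ denote all the variables so far, and add variables $y\in\F_2^t$. Write $e_i$ for the standard basis vectors and $\mathbf1$ for their sum. Consider the disjoint \emph{heavy} sets
\[ \{y=0\},\qquad\{y=e_i,\ g_i(x)=0\}\quad(1\le i\le t),\qquad\{y=\mathbf1,\ \omega(x)=0\}, \]
and let $\mu$ be their total density. Let $f=1$ on the heavy sets, $f=2^{-2d}(-1)^{F(u,v)}$ on the \emph{light} set $\{y=\mathbf1,\ \omega(x)=1\}$, and $f=0$ elsewhere. Let $\Delta=2^{-2d}\cdot2^{-t-j+2}$ be the total weight of the light set. We claim that $\unorm f\ge\mu+\Delta/2$ if the formula is satisfiable, and that $\unorm f\le\mu+\Delta/4$ otherwise.

Suppose that the formula is satisfiable. Take $W\in\cL$ such that $F+W$ has rank one. By \eqref{eq:ideal}, $\omega W=\sum_ig_iA_i$ in $\cE$, with $A_i$ homogeneous of degree $j-\deg g_i$. As functions, $\omega W=\sum_ig_iA_i+E$ with $\deg E\le j-1$. The polynomial
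\[ P=\sum_iy_ig_iA_i+y_1y_2E \]
has degree at most $d$, vanishes on the heavy sets, and equals $W$ on the light set. Since $\E(-1)^{F+W}=1/2$, its correlation with $f$ is $\mu+\Delta/2$.

Now suppose that the formula is unsatisfiable, and let $\deg P\le d$. The indicator of each heavy set has degree at most $t+j$. If $P$ does not vanish on one of them, then Lemma~\ref{lem:basic}(a), applied to the product, shows that $P=1$ on a subset of density at least $2^{-t-2d}\ge\Delta$. The correlation is then at most $\mu-2\Delta+\Delta<\mu$.

So assume that $P$ vanishes on the heavy sets. As $P(0,\cdot)=0$, we can write $P$ as $\sum_iy_iP_i(x)$ with $\deg P_i\le j$, plus terms of degree at most $j-1$ in $x$ that involve at least two of the $y_i$. The function $P_i=P(e_i,\cdot)$ vanishes wherever $g_i$ does, so $[P_i]_j\in I$ by Lemma~\ref{lem:regular}. Hence $B=P(\mathbf1,\cdot)$ has degree at most $j$, and $[B]_j=\sum_i[P_i]_j\in I$.

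Since $B$ vanishes wherever the monomial $\omega$ does, $B=\omega W$ for a function $W$ of degree at most $2$ in the other variables. By \eqref{eq:ideal}, $([W]_2)|_{u,v}\in\cL$. Every matrix in $F+\cL$ has rank at least $2$, so the alternating form associated with $F+W$ has rank at least $4$. A quadratic whose alternating form has rank $R$ has bias at most $2^{-R/2}$. Thus $|\E(-1)^{F+W}|\le1/4$, and the correlation is at most $\mu+\Delta/4$. This proves the claim.

Run the algorithm with $\eps=\Delta/40=2^{-O(t)}$. Then estimate $\mu$ and the correlation of the output to within $\eps$ by sampling. This distinguishes the two cases.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Use Lemma~\ref{lem:hard1} if $c_d=d$, and Lemma~\ref{lem:hard2} otherwise. In both cases $\ell=O(N^{1/c_d})$ and $n=\poly(N)$. Since $c_d>1$, the reduction takes time $2^{o(N)}$. An algorithm with running time $\poly(n)\exp(o(\ell^{c_d}))$ would therefore decide the formula in time $2^{o(N)}$.
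\end{proof}

\begin{remark}
The same bound holds for $\pm1$-valued inputs, that is, for decoding Reed-Muller codes. Add $O(\log(n/\eps))$ dummy variables $z$, and let the values $\tilde f(x,z)$ be independent random signs with mean $f(x)$, generated when first queried. By Hoeffding's inequality and a union bound, with high probability every correlation changes by at most $\eps$. Dummy variables do not change the optimum. Hence, by Markov's inequality, fixing $z$ at random in a nearly optimal polynomial for $\tilde f$ gives, with probability $9/10$, a polynomial within $O(\eps)$ of the optimum for $f$.
\end{remark}

\section{Discussion}

Theorems~\ref{thm:main} and~\ref{thm:lower} place the optimal exponent of $\log(1/\eps)$ between $c_d$ and $2^{d-1}$. The two agree for $d=2$, and both are $2^{\Theta(d)}$, but we have not determined the exponent for any $d\ge3$. For cubics it lies between $3$ and $4$. We also do not know whether the second term in the query bound is needed when $d\ge3$.

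Our lower bound concerns additive approximation. It leaves open whether correlation $\tau^{O(1)}$, where $\tau=\unorm f$, can be found in time $\poly(n,1/\tau)$ for $d\ge3$, as it can for $d=2$ \cite{ADGG}.

Finally, the bounds in Theorem~\ref{thm:decomp} are only as good as the inverse theorem supplied to it. Any improvement there, in particular in low characteristic, carries over to the algorithm without further work.

\begin{thebibliography}{CBADG}
\small
\bibitem[AKKLR]{AKKLR} N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn and D. Ron, Testing Reed-Muller codes, \emph{IEEE Trans. Inform. Theory} 51 (2005).
\bibitem[ADGG]{ADGG} S. Arunachalam, A. Dutt, S. Grewal and A. Gupte, Marton's conjecture in polynomial time, arXiv:2609.20771.
\bibitem[BRTW]{BRTW} E. Ben-Sasson, N. Ron-Zewi, M. Tulsiani and J. Wolf, Sampling-based proofs of almost-periodicity results and algorithmic applications, arXiv:1210.6917.
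\bibitem[BHT]{BHT} A. Bhattacharyya, P. Hatami and M. Tulsiani, Algorithmic regularity for polynomials and applications, SODA 2015.
\bibitem[BV]{BV} A. Bogdanov and E. Viola, Pseudorandom bits for polynomials, \emph{SIAM J. Comput.} 39 (2010).
\bibitem[BC]{BC} J. Bri\"et and D. Castro-Silva, A near-optimal quadratic Goldreich-Levin algorithm, arXiv:2505.13134.
\bibitem[CBADG]{CBADG} D. Castro-Silva, J. Bri\"et, S. Arunachalam, A. Dutt and T. Gur, An algorithmic polynomial Freiman-Ruzsa theorem, arXiv:2604.04547.
\bibitem[CGYZ]{CGYZ} S. Chen, W. Gong, Q. Ye and Z. Zhang, Stabilizer bootstrapping: a recipe for efficient agnostic tomography and magic estimation, STOC 2025.
\bibitem[GL]{GL} O. Goldreich and L. Levin, A hard-core predicate for all one-way functions, STOC 1989.
\bibitem[GKZ]{GKZ} P. Gopalan, A. Klivans and D. Zuckerman, List-decoding Reed-Muller codes over small fields, STOC 2008.
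\bibitem[GGMT]{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025); and Marton's conjecture in abelian groups with bounded torsion, 2024.
\bibitem[GP]{GP} B. Green and S. Peluse, A polynomial inverse theorem for the $U^4(\mathbf F_p^n)$-norm, arXiv:2612.13906.
\bibitem[HL]{HL} H. Hatami and S. Lovett, Estimating the distance from testable affine-invariant properties, FOCS 2013.
\bibitem[IPZ]{IPZ} R. Impagliazzo, R. Paturi and F. Zane, Which problems have strongly exponential complexity?, \emph{J. Comput. System Sci.} 63 (2001).
\bibitem[JST]{JST} A. Jamneshan, O. Shalom and T. Tao, A Host-Kra $\F_2^\omega$-system of order 5 that is not Abramov of order 5, and non-measurability for the inverse theorem for the $U^6(\F_2^n)$ norm, 2023.
\bibitem[KLT]{KLT} D. Kim, A. Li and J. Tidor, Cubic Goldreich-Levin, arXiv:2207.13281.
\bibitem[LEO]{LEO} L. Leone, J. Eisert and S. F. E. Oliviero, The unbearable hardness of deciding about magic, preprint, 2026.
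\bibitem[McC]{McC} J. McCullough, A family of ideals with few generators in low degree and large projective dimension, \emph{Proc. Amer. Math. Soc.} 139 (2011).
\bibitem[Mil]{Mil} L. Mili\'cevi\'c, A quasipolynomial inverse theorem for the $\mathsf U^k(\F_p^n)$ norm in the high characteristic, arXiv:2609.33733.
\bibitem[Sam]{Sam} A. Samorodnitsky, Low-degree tests at large distances, STOC 2007.
\bibitem[TZ]{TZ} T. Tao and T. Ziegler, The inverse conjecture for the Gowers norm over finite fields in low characteristic, \emph{Ann. Comb.} 16 (2012).
\bibitem[TW]{TW} M. Tulsiani and J. Wolf, Quadratic Goldreich-Levin theorems, arXiv:1105.4372.
\end{thebibliography}

\end{document}
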